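\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\numberwithin{equation}{section}

\title[Optimal bounds for extremal solutions]{Optimal bounds for extremal solutions of semilinear equations with the spectral fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u^*$ be the extremal solution of $(-\Delta)^su=\lambda f(u)$, where $(-\Delta)^s$, $0<s<1$, is a power of the Dirichlet Laplacian of a smooth bounded domain of $\R^n$, and $f$ is positive, nondecreasing and superlinear. In the ball, we determine exactly the pairs $(n,s)$ for which $u^*$ is always bounded, and we find the largest possible rate of blow-up for all other pairs. For convex $f$, we prove that $u^*$ is bounded in every smooth domain in the same optimal range. In the remaining dimensions it is bounded as soon as the lower growth exponent of $f$ is below the Joseph--Lundgren exponent.
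\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a smooth bounded domain and let $s\in(0,1)$. This paper deals with the problem
\begin{equation}\label{problem}
\left\{
\begin{array}{ll}
(-\Delta)^{s}u=\lambda f(u)&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{array}
\right.
\end{equation}
The operator is the spectral one: if $(\mu_k,\varphi_k)$ are the normalized Dirichlet eigenpairs of $-\Delta$, with $\varphi_1>0$, then $(-\Delta)^s\varphi_k=\mu_k^s\varphi_k$. Its energy space $\HH$ consists of the functions $u=\sum u_k\varphi_k$ with $\|u\|_\HH^2=\sum\mu_k^su_k^2<\infty$. Throughout,
\begin{equation}\label{hypf}
f\text{ is smooth and nondecreasing},\qquad f(0)>0,\qquad \lim_{t\to+\infty}\frac{f(t)}t=+\infty.
\end{equation}
We take the following facts from Capella, D\'avila, Dupaigne and Sire \cite[Proposition 1.3, Sections 3 and 4]{CDDS}.

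\begin{prop}\label{exist}
There is $\lambda^*\in(0,\infty)$ such that \eqref{problem} has no bounded solution for $\lambda>\lambda^*$, and has a minimal solution $u_\lambda\in\HH\cap C^\infty(\Omega)\cap C(\overline\Omega)$ for $0<\lambda<\lambda^*$. This solution lies below every bounded nonnegative supersolution, increases with $\lambda$, and is semi-stable:
\begin{equation}\label{stable}
\int_\Omega\lambda f'(u_\lambda)\xi^2\,dx\le\|\xi\|_\HH^2\qquad\text{for all }\xi\in\HH.
\end{equation}
The integrals $\int_\Omega f(u_\lambda)\varphi_1$ are bounded, and $u^*=\lim_{\lambda\nearrow\lambda^*}u_\lambda$ is a weak solution, called the extremal solution. If $\Omega=B_1$, then $u_\lambda$ is radially decreasing.
\end{prop}

The main theorem of \cite{CDDS} concerns $\Omega=B_1$. Put $\gamma_0=n/2-1-s-\sqrt{n-1}$. The theorem gives $u^*\in L^\infty$ if $\gamma_0<0$, that is, if $n<2(s+2+\sqrt{2(s+1)})$. Otherwise it gives $u^*\le C|x|^{-\mu}$ for all $\mu>\gamma_0$. (In the arXiv version the inequality on $\mu$ is printed in the reverse direction; we quote what the proof gives.)

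The correct exponent is a different one. Set
\begin{equation}\label{defl}
a=\frac{n-2s}2,\qquad \ell(q)=2^s\,\frac{\Gamma(q/2+s)}{\Gamma(q/2)},\qquad H=\ell(a)^2 ,
\end{equation}
so that $H$ is the best constant in the fractional Hardy inequality \cite{Herbst}. Let $\gamma=\gamma(n,s)$ be the unique solution of
\begin{equation}\label{defgamma}
\ell(2+\gamma)\,\ell(2a-\gamma)=H,\qquad -2<\gamma<a-1 .
\end{equation}
We check in Section \ref{gammasec} that $\gamma$ is well defined, that $\gamma<\gamma_0$ for $n\ge3$, and that
\begin{equation}\label{range}
\gamma<0\quad\Longleftrightarrow\quad
\frac{\Gamma(\frac n2)\,\Gamma(1+s)}{\Gamma(\frac{n-2s}2)}>\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}.
\end{equation}
Our first result treats the ball, with no assumption beyond \eqref{hypf}.

\begin{theorem}\label{thmball}
Let $\Omega=B_1$ and assume \eqref{hypf}.

(a) If $\gamma<0$, then $u^*\in L^\infty(B_1)$.

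(b) If $\gamma=0$, then $u^*(x)\le C\log(2/|x|)$ in $B_1$.

(c) If $\gamma>0$, then $u^*(x)\le C|x|^{-\gamma}$ in $B_1$.

\noindent In cases (b) and (c) we also have $f(u^*(x))\le C|x|^{-\gamma-2s}$.
\end{theorem}

For convex nonlinearities the ball can be replaced by an arbitrary smooth domain.

\begin{theorem}\label{thmdomain}
Let $\Omega$ be any smooth bounded domain and let $f$ be convex and satisfy \eqref{hypf}. Then $u^*\in L^\infty(\Omega)$ in each of the following cases:

(a) $\gamma<0$;

(b) $\gamma\ge0$ and $\liminf_{t\to+\infty}f(t)/t^p=0$ for some $p$ with $(p-1)\gamma<2s$.
\end{theorem}

The condition $\gamma<0$, the rates in Theorem \ref{thmball}, and the exponent $1+2s/\gamma$ in Theorem \ref{thmdomain} are all optimal.

\begin{theorem}\label{thmsharp}
Let $\Omega=B_1$ and $\gamma\ge0$. There is a convex $f$ satisfying \eqref{hypf} such that, as $x\to0$,
$$
u^*(x)\sim\frac1H\log\frac1{|x|}\quad\text{if }\gamma=0,\qquad
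u^*(x)\sim\frac{|x|^{-\gamma}}{\gamma H}\quad\text{if }\gamma>0 .
$$
For large $t$, $f(t)$ is comparable to $e^{2sHt}$ in the first case and to $t^{1+2s/\gamma}$ in the second.
\end{theorem}

\begin{remark}
Condition \eqref{range} holds for all $s$ if $n\le7$, for $s>0.282\ldots$ if $n=8$, for $s>0.632\ldots$ if $n=9$, and never if $n\ge10$; see \cite{RO}. At $s=1$, formula \eqref{defgamma} gives $\gamma=n/2-2-\sqrt{n-1}$, and $1+2/\gamma$ is the exponent of Joseph and Lundgren \cite{JL}.
\end{remark}

\begin{remark}
One would like Theorem \ref{thmdomain}(a) to hold without convexity. We have not been able to decide this when $\Omega$ is not a ball.
\end{remark}

For $s=1$, Cabr\'e and Capella \cite{CC} proved boundedness in the ball for $n\le9$, and Villegas \cite{Vil} found the sharp pointwise bounds in higher dimensions. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} reached $n\le9$ in general domains.

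For $s<1$, the work that followed \cite{CDDS} concerns a different operator, the fractional Laplacian of $\R^n$ with exterior data. Ros-Oton and Serra \cite{ROS} began the study of its extremal solutions. Ros-Oton \cite{RO} found condition \eqref{range} for $f(u)=e^u$ in symmetric convex domains, and Sanz-Perela \cite{SP} obtained the range of \cite{CDDS} for radial solutions. Recently Xiao \cite{Xiao} proved an interior H\"older estimate under \eqref{range} for nonnegative convex $f$, and deduced that extremal solutions are bounded in convex domains. Peng and Zou \cite{PZ} then estimated the interior singular set; for convex, regularly varying $f$ below the Joseph--Lundgren exponent they show that it is empty. These two papers do not treat the spectral operator or nonconvex $f$. For \eqref{problem} we know of no earlier improvement of \cite{CDDS}.

Our proofs combine the Birman--Schwinger form of \eqref{stable} with an inequality for the modulus of $\ell$. This gives a weighted inequality that remains valid at the endpoint exponent (Section \ref{weighted}). We use it with a truncated weight, in the spirit of \cite{Vil}. For nonradial functions we rely on an idea of Xiao \cite{Xiao}: the radial derivative is corrected by the Dirichlet-to-Neumann map of the ball, convexity makes the result a subsolution of an intertwined equation, and symbols are compared on the logarithmic cylinder. This leads to a Liouville theorem (Section \ref{liouvillesec}). Theorem \ref{thmdomain} follows by the blow-up method of \cite{GS}, performed at heights selected according to $f$.

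\section{Preliminaries}

In double integrals the variables are $x$ and $x'$, and we abbreviate $\phi=\phi(x)$, $\phi'=\phi(x')$ there. We write $x=r\omega$ and $x'=r'\omega'$ with $\omega,\omega'\in S^{n-1}$. A kernel and its integral operator are denoted by the same letter.

\subsection{The Green function}
Let $p_\Omega$ be the kernel of the Dirichlet heat semigroup $e^{t\Delta_\Omega}$. By the spectral theorem, the inverse of $(-\Delta)^s$ has kernel
\begin{equation}\label{green}
G_\Omega(x,x')=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}p_\Omega(t,x,x')\,dt,
\end{equation}
and
\begin{equation}\label{energy}
\langle u,\xi\rangle_\HH=\frac s{\Gamma(1-s)}\int_0^\infty t^{-1-s}\int_\Omega(u-e^{t\Delta_\Omega}u)\,\xi\,dx\,dt .
\end{equation}
We use \eqref{green} for unbounded domains too. Thus $G:=G_{\R^n}=c_{n,s}|x-x'|^{-2a}$ is the Riesz kernel, and $0\le G_\Omega\le G$.

For $x$ in a compact subset of $\Omega$, the maximum principle in $x'$ gives $0\le p_{\R^n}-p_\Omega\le C\min\{1,t^{-n/2}\}$. Extended by zero to $t\le0$, this difference is caloric in $(t,x)$. Interior estimates then show that
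\begin{equation}\label{regpart}
|\nabla_x^k(G-G_\Omega)|\le C_{k,\Omega'}\quad\text{in }\Omega'\times\Omega,\qquad \Omega'\Subset\Omega,\ k\ge0.
\end{equation}
In a smooth bounded domain we also have the classical estimate
\begin{equation}\label{heat}
\|\nabla^ke^{t\Delta_\Omega}\phi\|_\infty\le C_kt^{-k/2}\|\phi\|_\infty\qquad(t>0,\ k\ge0).
\end{equation}
It follows from parabolic boundary regularity for $t\le1$ and from exponential decay for $t\ge1$. Its constants do not change under dilations and rigid motions of $\Omega$.

\subsection{The dual form of stability}

\begin{lemma}\label{duallemma}
The potential $V=\lambda f'(u_\lambda)\ge0$ satisfies
\begin{equation}\label{dual}
\iint G_\Omega\,(V\phi)(V\phi)'\le\int V\phi^2
\end{equation}
for all bounded $\phi$ with compact support in $\Omega$.

Moreover, in any domain and for any bounded $V\ge0$, \eqref{dual} has the following consequence. If $g\ge0$ has compact support, $w$ is bounded, and $g\le Vw$ a.e.\ on $\{g>0\}$, then
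\begin{equation}\label{dual2}
\iint G_\Omega\,gg'\le\int gw .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=G_\Omega(V\phi)$. The left side of \eqref{dual} is $\|\xi\|_\HH^2=\int V\phi\xi$, which is at most $(\int V\phi^2)^{1/2}\|\xi\|_\HH$ by \eqref{stable}. For \eqref{dual2}, take $\phi=g/V$ on $\{g>0\}$ and $\phi=0$ elsewhere.
\end{proof}

\subsection{The function $\ell$}\label{gammasec}
Let $\Psi=(\log\Gamma)''$, so that $\Psi(z)=\int_0^\infty te^{-zt}(1-e^{-t})^{-1}dt$. On $(0,\infty)$ this function is positive, decreasing and log-convex. We have
\begin{equation}\label{logl}
(\log\ell)'(q)=\frac12\int_0^s\Psi(q/2+\sigma)\,d\sigma=\int_0^\infty e^{-(q-1+s)t}\,\frac{\sinh st}{\sinh t}\,dt .
\end{equation}
Hence $\ell$ is increasing and strictly log-concave. As $\mu$ runs from $-2$ to $a-1$, the product $\ell(2+\mu)\ell(2a-\mu)$ therefore increases from $0$ to $\ell(a+1)^2>H$. So $\gamma$ is well defined.

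The inequality in \eqref{range} reads $\ell(2)\ell(2a)>H$. If $a>1$, it is equivalent to $\gamma<0$ by the monotonicity just noted. If $a\le1$, both statements are true.

Since $\sinh st/\sinh t$ decreases, \eqref{logl} also shows that $\log\ell(q)$ is a strictly convex function of $\log(q-1+s)$. For $q=2+\gamma_0$, $2a-\gamma_0$ and $a$, the values of $q-1+s$ are $n/2-\sqrt{n-1}$, $n/2+\sqrt{n-1}$ and their geometric mean $n/2-1$. So $\ell(2+\gamma_0)\ell(2a-\gamma_0)>H$ for $n\ge3$, that is, $\gamma<\gamma_0$.

\begin{lemma}\label{gammalemma}
Let $q_0,q_1,q_2\ge1$ satisfy $\ell(q_1)\ell(q_2)\ge\ell(q_0)^2$. Then
$$
|\ell(q_1+z)|\,|\ell(q_2+z)|\ge|\ell(q_0+z)|^2\qquad\text{whenever }\re z\ge0 .
$$
\end{lemma}

\begin{proof}
We use Chebyshev's inequality in this form: the mean of a nondecreasing function does not decrease when the weight is multiplied by a positive nondecreasing factor.

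From $\frac{t}{2\sinh(t/2)}=\frac\pi2\int_\R e^{ity}\cosh^{-2}(\pi y)\,dy$ we obtain, for $b>0$ and $\tau\in\R$,
$$
\re\Psi(\tfrac12+b+i\tau)=\frac\pi2\int_\R\frac{b\,dy}{(b^2+y^2)\cosh^2\pi(y-\tau)}
=\pi\int_0^\infty\frac{b\,F_\tau(y)\,dy}{(b^2+y^2)\cosh^2\pi y},
$$
where
$$
F_\tau(y)=\frac{(1-\tanh\pi\tau\tanh\pi y)^{-2}+(1+\tanh\pi\tau\tanh\pi y)^{-2}}{2\cosh^2\pi\tau}.
$$
The function $F_\tau$ is positive and nondecreasing on $(0,\infty)$, and $F_0=1$. For $b_1<b_2$, the factor $(b_1^2+y^2)/(b_2^2+y^2)$ increases with $y$. Therefore $\re\Psi(t+i\tau)/\Psi(t)$ is positive and nondecreasing in $t>1/2$.

By log-convexity, $\Psi(t+c)/\Psi(t)$ is nondecreasing in $t$ for every $c\ge0$. Multiplying the two ratios, we see that $\varrho(t)=\re\Psi(t+z/2)/\Psi(t)$ is positive and nondecreasing in $t>1/2$. By \eqref{logl},
$$
\frac{\frac d{dq}\log|\ell(q+z)|}{\frac d{dq}\log\ell(q)}
=\frac{\int_0^s\varrho(q/2+\sigma)\Psi(q/2+\sigma)\,d\sigma}{\int_0^s\Psi(q/2+\sigma)\,d\sigma}.
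$$
This quotient is positive. It is also nondecreasing in $q>1$: raising $q$ raises $\varrho(q/2+\sigma)$ and multiplies the weight by a nondecreasing function of $\sigma$. Hence, for $q\ge1$, $\log|\ell(q+z)|$ is a convex increasing function of $\log\ell(q)$. The lemma follows.
\end{proof}

\section{A weighted inequality}\label{weighted}

Let $Y_k$ denote a spherical harmonic of degree $k$, and define $\Lambda$ on $S^{n-1}$ by $\Lambda Y_k=kY_k$. The kernel of $e^{-\sigma\Lambda}$ is the Poisson kernel
$$
P_\sigma(\omega,\omega')=\frac{1-e^{-2\sigma}}{|S^{n-1}|\,|\omega-e^{-\sigma}\omega'|^{n}} .
$$
Following \cite{Xiao}, up to a factor $r$, we let $\Lambda$ act on each sphere centered at the origin and put
$$
D\phi=r^{-1}\Lambda\phi-\partial_r\phi .
$$
For radial functions, $D\phi=-\partial_r\phi$.

Let $\nu(\sigma)=2^{1-s}\Gamma(s)^{-1}(1-e^{-2\sigma})^{s-1}$. By the Beta integral, $\int_0^\infty e^{-q\sigma}\nu(\sigma)\,d\sigma=1/\ell(q)$. With $\delta=\delta(x,x')=|\log(r/r')|$, define for $m=0,1$
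\begin{equation}\label{kernels}
G_m(x,x')=(rr')^{-a}\int_0^\infty e^{-(a+m)(2\sigma+\delta)}P_{2\sigma+\delta}(\omega,\omega')\,\nu(\sigma)\nu(\sigma+\delta)\,d\sigma .
\end{equation}
Take the two arguments of $\nu$ as variables $\sigma_1,\sigma_2$, ordered so that $r'=re^{\sigma_1-\sigma_2}$. For $-2a-m<\re z<m$ we find
\begin{equation}\label{symbol}
\begin{aligned}
G_m(r^{z-2s}Y_k)&=r^zY_k\int_0^\infty\!\!\int_0^\infty e^{-(k+m-z)\sigma_1-(k+m+2a+z)\sigma_2}\nu(\sigma_1)\nu(\sigma_2)\,d\sigma_1d\sigma_2\\
&=\frac{r^zY_k}{\ell(k+m-z)\,\ell(k+m+2a+z)} .
\end{aligned}
\end{equation}
For $m=0$ this is the classical formula for the Riesz potential of $r^{z-2s}Y_k$ (see \cite{Rubin,DKK}; factorizations such as \eqref{kernels} are treated in \cite{Rubin}). Hence $G_0=G$, by uniqueness for the Mellin transform.

We write $K=G_1$. By \eqref{kernels}, $K$ is symmetric and homogeneous of degree $-2a$, and
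\begin{equation}\label{KG}
0<K\le e^{-\delta}G,\qquad G-K\ge c\rho^{-2a}\quad\text{if }\ \rho/4\le r,r'\le\rho/2 .
\end{equation}

\begin{prop}\label{key}
Assume that
\begin{equation}\label{beta}
0<\beta<a,\qquad\beta\le a-1-\gamma .
\end{equation}
Then every bounded $\phi\ge0$ with compact support satisfies
$$
\iint K\cosh(\beta\delta)\,\phi\phi'\le\iint G\,\phi\phi' .
$$
\end{prop}

\begin{proof}
If $\beta\le1$, this follows from \eqref{KG}. So assume $a>\beta>1$. By symmetry the left side equals $\int\phi\,r^{-\beta}K(r^\beta\phi)$.

The function $e^{(a+2s)t}\phi(e^t\omega)$ belongs to $L^2(\R\times S^{n-1})$. Expand it in the functions $e^{i\tau t}Y_k$. By \eqref{symbol} and Plancherel's theorem, the two sides are diagonal quadratic forms with multipliers
$$
\frac1{\ell(k+a+1-\beta-i\tau)\,\ell(k+a+1+\beta+i\tau)}\qquad\text{and}\qquad\frac1{|\ell(k+a+i\tau)|^2}.
$$
Since $a-1-\beta\in[\gamma,a-1)$, we have $\ell(a+1-\beta)\ell(a+1+\beta)\ge\ell(a)^2$. By Lemma \ref{gammalemma} and the identity $|\ell(\bar q)|=|\ell(q)|$, the modulus of the first multiplier is at most the second.
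\end{proof}

We now localize. Fix, for the rest of the paper, smooth radial cutoffs with
$$
\one_{B_{1/4}}\le\zeta\le\one_{B_{1/2}},\qquad \one_{B_{3/4}}\le\chi\le\one_{B_{7/8}} .
$$

\begin{lemma}\label{intertwine}
If $h\ge0$ is locally Lipschitz in $B_1$, then
$$
DG(\chi h)\le K\big(\chi(Dh)^+\big)+C\int_{B_1}h\qquad\text{a.e. in }B_{1/2}.
$$
\end{lemma}

\begin{proof}
We have $D(r^zY_k)=(k-z)r^{z-1}Y_k$ and $q\,\ell(q+2)=(q+2s)\ell(q)$. So \eqref{symbol} shows that $DG$ and $KD$ agree on $r^{z-2s}Y_k$ for $\re z=-a$. The function $e^{(a+2s)t}(\chi h)(e^t\omega)$ lies in $H^1(\R\times S^{n-1})$, so Plancherel's theorem gives
$$
DG(\chi h)=KD(\chi h)=K(\chi Dh-h\,\partial_r\chi).
$$
It remains to note that $0<K\le G$ and that $\partial_r\chi=0$ in $B_{3/4}$.
\end{proof}

Let $\kappa=\max\{2a-2,0\}$. The kernel $|x-x'|^{-\kappa}$ is positive semidefinite, so
$$
\|g\|_*^2=\iint|x-x'|^{-\kappa}gg'
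$$
defines a seminorm. It is monotone on nonnegative functions, and $\int g\le C\|g\|_*$ if $g\ge0$ is supported in $B_1$.

Given $\beta$ as in \eqref{beta} and $0<\rho\le1/8$, set
$$
\eta_\rho=\max\{r,\rho\}^{-\beta},\qquad
\EE_\rho=\eta_\rho\eta_\rho'\Big(\cosh(\beta\delta)-\cosh\log\frac{\eta_\rho}{\eta_\rho'}\Big)\ge0 .
$$

\begin{lemma}\label{local}
Let $g\ge0$ be bounded and supported in $B_1$, and define
$$
Q(\xi)=\iint G\,\xi\xi'gg'-\int\xi^2g\,Kg=\iint\Big[(G-K)\xi\xi'-\frac K2(\xi-\xi')^2\Big]gg' .
$$
Then, with $g_0=g\one_{\{r>1/8\}}$ and $C$ independent of $g$ and $\rho$,
$$
\iint_{B_{1/4}\times B_{1/4}}K\EE_\rho\,gg'\le Q(\zeta\eta_\rho)+C\|g_0\|_*^2+C\|g_0\|_*\int\eta_\rho^2g .
$$
\end{lemma}

\begin{proof}
Let $\xi=\zeta\eta_\rho$. Proposition \ref{key} with $\phi=\xi g$ gives
$$
Q(\xi)\ge\iint K\Big[(\cosh(\beta\delta)-1)\xi\xi'-\frac12(\xi-\xi')^2\Big]gg' .
$$
On $B_{1/4}\times B_{1/4}$ the bracket equals $\EE_\rho$. Elsewhere we discard its first term. If $r,r'>1/8$, then $K(\xi-\xi')^2\le C|x-x'|^{2-2a}\le C|x-x'|^{-\kappa}$. Up to symmetry, the only case left is $r\le1/8$, $r'\ge1/4$. There $K(\xi-\xi')^2\le C\eta_\rho(x)^2$.
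\end{proof}

\section{Proof of Theorem \ref{thmball}}

Let $u=u_\lambda$, $h=\lambda f(u)$, $V=\lambda f'(u)$ and $g=-\chi\,\partial_rh\ge0$. No constant below depends on $\lambda$. Since $h$ is radially nonincreasing and $\int h\varphi_1\le C$, for each $\ep>0$ we have
\begin{equation}\label{apriori}
\int_{B_1}h\le C,\qquad h\le C_\ep\ \text{ in }\{r\ge\ep\},\qquad\int_{\{r>\ep\}}g\le C_\ep .
\end{equation}
As $g$ is radial and $\kappa<n-1$, it follows that $\|g_0\|_*\le C$.

If $\gamma\ge0$, put $\mu=\gamma$. If $\gamma<0$, fix $\mu$ with $\max\{\gamma,-1\}<\mu<\min\{0,a-1\}$. In both cases $\beta=a-1-\mu$ satisfies \eqref{beta}.

\step1 We claim that every bounded $\xi\ge0$ vanishing outside $B_{1/2}$ satisfies
\begin{equation}\label{Qball}
Q(\xi)\le C\Big(\int\xi g\Big)^2+C\int\xi^2g .
\end{equation}
By \eqref{regpart} and \eqref{apriori}, the radial function $u-G(\chi h)$ has gradient bounded by $C$ in $B_{1/2}$. So $Du\le Kg+C$ there, by Lemma \ref{intertwine}. Since $\xi g=V\xi Du$, \eqref{dual2} gives
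$$
\iint G_{B_1}\xi\xi'gg'\le\int\xi^2g\,(Kg+C).
$$
As $G\le G_{B_1}+C$ in $B_{1/2}\times B_{1/2}$, this proves \eqref{Qball}.

\step2 Set
$$
\Theta(\rho)=\rho^{-a-\beta}\int_{B_{\rho/2}\setminus B_{\rho/4}}g,\qquad
Z(\rho)=1+\Big(\int\eta_\rho g\Big)^2+\int\eta_\rho^2g .
$$
We claim that $\Theta(\rho)^2\le CZ(\rho)$ for $\rho\le1/8$. By Lemma \ref{local} and \eqref{Qball},
\begin{equation}\label{first}
\iint_{B_{1/4}\times B_{1/4}}K\EE_\rho\,gg'\le CZ(\rho).
\end{equation}
Since $\EE_\rho$ vanishes for $r=r'$, we need a second test function. Take a smooth $\vartheta$ with $\one_{[1/4,1/2]}\le\vartheta\le\one_{[1/8,3/4]}$, and let $\xi=\rho^{-\beta}\vartheta(r/\rho)\le\eta_\rho$. Then
\begin{equation}\label{compare}
(\xi-\xi')^2\le C\EE_\rho .
\end{equation}
To check this, let $r\le r'$. If $r'\le\rho$, then $\EE_\rho\ge\frac12\beta^2\rho^{-2\beta}\delta^2$, and $\vartheta$ is Lipschitz in the logarithmic variable. If $r'>\rho$, we may assume $r\le3\rho/4$. With $t=\log(r'/\rho)$ we then have $\delta\ge t+\log(4/3)$, so that
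$$
\EE_\rho=\rho^{-2\beta}e^{-\beta t}(\cosh\beta\delta-\cosh\beta t)\ge c\rho^{-2\beta}.
$$
This proves \eqref{compare}.

In $\iint K(\xi-\xi')^2gg'$, the pairs with a point outside $B_{1/4}$ contribute at most $C\int\xi^2g$. Hence \eqref{KG} and \eqref{Qball}--\eqref{compare} yield
$$
c\,\Theta(\rho)^2\le\iint(G-K)\xi\xi'gg'=Q(\xi)+\frac12\iint K(\xi-\xi')^2gg'\le CZ(\rho).
$$

\step3 Conclusion. The number $S=\sup_{\rho\le1/8}\Theta(\rho)$ is finite, because $g$ is bounded and $a+\beta<n$. We use \eqref{apriori} outside $B_\ep$ and sum over dyadic annuli inside $B_\ep$. This gives
$$
\int r^{-\beta}g\le C_\ep+C\ep^aS,\qquad\int r^{-2\beta}g\le C_\ep+C\ep^{a-\beta}S .
$$
By Step 2, $S^2\le C_\ep+C\ep^{2a}S^2+CS$. Taking $\ep$ small, we get $S\le C$. In terms of $h$, this means
$$
h(\rho/4)-h(\rho/2)\le C\rho^{1-n+a+\beta}=C\rho^{-2s-\mu}\qquad(\rho\le1/8).
$$
Summing over dyadic radii, we obtain $h\le Cr^{-2s-\bar\mu}$ in $B_1$, where $\bar\mu=\max\{\mu,-s\}$. Therefore
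$$
u_\lambda(x)\le C\int_{B_1}|x-x'|^{2s-n}|x'|^{-2s-\bar\mu}\,dx' .
$$
Note that $2s+\bar\mu<n$. The integral is bounded if $\bar\mu<0$, at most $C\log(2/r)$ if $\bar\mu=0$, and at most $Cr^{-\bar\mu}$ if $\bar\mu>0$. The theorem follows as $\lambda\nearrow\lambda^*$.\qed

\section{A Liouville theorem}\label{liouvillesec}

\begin{prop}\label{liouville}
Let $h,V\ge0$ be bounded on $\R^n$, with $h$ continuous, and let $V$ satisfy \eqref{dual} in $\R^n$. Assume that, for some $\mu>\max\{\gamma,-s\}$,
\begin{equation}\label{morrey}
\int_{B_r(x_0)}h\le Cr^{2a-\mu}\qquad\text{for all }x_0\in\R^n,\ r\ge1 .
\end{equation}
Assume also that the function
\begin{equation}\label{defv}
v(x)=\int\big(G(x,x')-G(0,x')\big)h(x')\,dx'
\end{equation}
satisfies
\begin{equation}\label{convex}
h(x)-h(x')\le V(x)\big(v(x)-v(x')\big)\qquad\text{for a.e. }x\text{ and all }x' .
\end{equation}
Then $h(0)=0$.
\end{prop}

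\begin{proof}
By \eqref{morrey}, the mean of $h$ over $B_r$ tends to zero as $r\to\infty$. It therefore suffices to prove that $Dh\le0$ a.e., since the spherical means of $h$ are then nondecreasing. For this purpose we may decrease $\mu$ and assume instead that $\max\{\gamma,-1\}<\mu<a-1$.

Because $\mu>-1$, \eqref{morrey} and \eqref{defv} give
\begin{equation}\label{tail}
v=G(\chi h)+\psi,\qquad|\nabla\psi|+|\nabla^2\psi|\le C\quad\text{in }B_{1/2},
\end{equation}
and the same holds around any other center. By \eqref{convex}, increments of $h$ are bounded by $\|V\|_\infty$ times those of $v$. We can thus iterate the Schauder estimates for Riesz potentials. We find that $\nabla v$ is bounded and uniformly $\theta$-H\"older for some $\theta\in(0,1)$, and that $h$ is Lipschitz. Then \eqref{convex} implies, a.e.,
\begin{equation}\label{linearized}
\nabla h=V\nabla v,\qquad Dh\le V\,Dv .
\end{equation}
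For the second relation, divide $h-P_\sigma h\le V(v-P_\sigma v)$ by $\sigma$ and let $\sigma\to0$.

For $R\ge2$ consider
$$
h_R(x)=R^{2s+\mu}h(Rx),\qquad v_R(x)=R^\mu v(Rx),\qquad V_R(x)=R^{2s}V(Rx).
$$
These functions satisfy \eqref{dual} and \eqref{morrey}--\eqref{linearized} with constants independent of $R$. Moreover, $\|V_R\|_\infty$ and $\|\nabla v_R\|_{C^\theta}$ grow at most like a power of $R$. We omit the index $R$ in Steps 1 and 2.

\step1 We prove that, uniformly in $R$,
\begin{equation}\label{BV}
\big\||\nabla h|\one_{B_1}\big\|_*\le C .
\end{equation}
The argument is related to the $BV$ estimate of \cite{CCS}; other energy estimates are proved in \cite{Xiao,PZ}. Put
$$
A=|\nabla h||\nabla h'|-\nabla h\cdot\nabla h'\ge0,\qquad
E=\sup_{x_0}\iint_{B_1(x_0)\times B_1(x_0)}G\,hh'<\infty .
$$
Apply \eqref{dual2} to $\zeta|\nabla h|=V\zeta|\nabla v|$ and insert \eqref{tail}. After symmetrization we get
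$$
\iint G\zeta\zeta'A\le\frac12\iint G(\zeta-\zeta')^2\,\nabla(\chi h)\cdot\nabla(\chi h)'+\int\zeta^2\nabla h\cdot\nabla\psi .
$$
The kernel $G(\zeta-\zeta')^2$ lies in $W^{2,1}_{\rm loc}$, and its second derivatives are bounded by $CG$ in $B_1\times B_1$. Integrating by parts in both terms, we obtain
\begin{equation}\label{kato}
\iint G\zeta\zeta'A\le C(1+E).
\end{equation}

We next bound $E$. Let $m_\rho(x)$ be the mean of $h$ over $B_\rho(x)$. Let $N\ge2$, $B=B_{N\rho}(x)$ and $|y|\le N\rho/2$. Then
$$
m_\rho(x)-m_\rho(x\mp y)\le C\rho^{-n}\int_B(y\cdot\nabla h)^\pm .
$$
The smaller of the two right sides is at most their geometric mean. Also $2(y\cdot\nabla h)^+(y\cdot\nabla h')^-\le|y|^2A$, as one sees by reflecting $\nabla h'$ across $y^\perp$ and applying the Cauchy--Schwarz inequality. Since $h\ge0$, it follows that
$$
m_\rho(x)\le m_\rho(x-y)+m_\rho(x+y)+CN\rho^{1-n}\Big(\iint_{B\times B}A\Big)^{1/2}.
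$$
After averaging over $y$, the first two terms add up to at most $2^{n+1}m_{N\rho}(x)$. We square, integrate in $x$ and use \eqref{kato}. For $e(\rho)=\rho^{2s}\int_{B_{1/8}}m_\rho^2$ this gives
$$
e(\rho)\le2^{2n+3}N^{-2s}e(N\rho)+C_N\rho^2(1+E)\qquad(N\rho\le1/8).
$$
Fix $N$ so that $2^{2n+3}N^{-2s}\le1/2$. Let $\ep\le1/16$ and $\rho_j=\ep N^{-j}$. As $e(\ep)\le C_\ep$ by \eqref{morrey}, we find
$$
\sum_{j\ge0}e(\rho_j)\le C_\ep+C\ep^2(1+E).
$$
On the other hand,
$$
G\le C_\ep+C\sum_{j\ge0}\rho_j^{2s-n}\one_{\{|x-x'|\le\rho_j\}},\qquad
\rho_j^{2s-n}\iint_{\{x\in B_{1/16},\,|x-x'|\le\rho_j\}}hh'\le Ce(\rho_j).
$$
All of this holds around any center. Covering a unit ball by balls of radius $1/16$, we get $E\le C_\ep+C\ep^2(1+E)$. Hence $E\le C$.

Finally, the kernel $|x-x'|^{-\kappa}\zeta\zeta'$ and its derivatives up to order two are bounded by $CG$. Therefore
$$
\big\|\zeta|\nabla h|\big\|_*^2=\iint|x-x'|^{-\kappa}\zeta\zeta'\,(A+\nabla h\cdot\nabla h')\le C(1+E)\le C .
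$$
A covering of $B_1$ gives \eqref{BV}.

\step2 We prove that
\begin{equation}\label{Dbound}
\|(Dh)^+\one_{B_1}\|_*\le C\log R .
\end{equation}
Let $M_\alpha\phi(r\omega)$ be the mean of $\phi(r\omega')$ over the points $\omega'$ at angle $\alpha$ from $\omega$. For $\sigma\le1$ we have $P_\sigma\le C\sigma|\omega-\omega'|^{-n}$. Hence, for Lipschitz $\phi$,
\begin{equation}\label{Lambda}
\Lambda\phi\le C\int_0^\pi\alpha^{-2}(\phi-M_\alpha\phi)^+\,d\alpha\quad\text{a.e.}
\end{equation}
In a ball $B_t$ with $t\le1$ we have $|\phi-M_\alpha\phi|\le Cr\alpha^{1+\theta}\|\nabla\phi\|_{C^\theta(B_t)}$. In particular $Dv$ and $(Dh)^+$ are bounded in $B_1$, and $|D\psi|\le C$ in $B_{1/2}$ uniformly in $R$.

Using \eqref{convex}, or integrating along great circles, we get two bounds in $B_1$:
$$
h-M_\alpha h\le CR^{c_0}r\alpha^{1+\theta},\qquad
h-M_\alpha h\le r\int_0^\alpha M_t|\nabla h|\,dt ,
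$$
with $c_0>0$ independent of $R$. In \eqref{Lambda} we use the first for $\alpha<\alpha_0=R^{-c_0/\theta}$ and the second for $\alpha\ge\alpha_0$. Thus
$$
(Dh)^+\le|\nabla h|+C+C\int_{\alpha_0}^\pi\alpha^{-2}\int_0^\alpha M_t|\nabla h|\,dt\,d\alpha\qquad\text{in }B_1 .
$$
By the Funk--Hecke formula, components of different spherical degree are orthogonal for $\|\cdot\|_*$, and $M_t$ multiplies each of them by a number in $[-1,1]$. So $M_t$ is a contraction for $\|\cdot\|_*$, and \eqref{Dbound} follows from \eqref{BV}.

\step3 Conclusion. Since $\mu>\max\{\gamma,-1\}$, we can choose $\beta$ satisfying \eqref{beta} and
$$
a-1-\mu<\beta<a-\frac{1+\mu}2 .
$$
Fix $r_0\ge2$, let $R\ge8r_0$, and put $\rho=r_0/R$ and $g=\chi(Dh_R)^+$. Applying \eqref{Dbound} with $rR$ in place of $R$, we obtain
$$
\int_{B_r}g\le Cr^{2a-1-\mu}\log R\qquad(\rho\le r\le1).
$$
As $2\beta<2a-1-\mu$, it follows that $\int\eta_\rho^2g\le C\log R$.

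By \eqref{tail} and Lemma \ref{intertwine}, $Dv_R\le Kg+C$ in $B_{1/2}$. With \eqref{linearized} and \eqref{dual2}, this gives $Q(\zeta\eta_\rho)\le C\int\eta_\rho^2g$. So Lemma \ref{local} and \eqref{Dbound} yield
$$
\rho^{-2\beta}\iint_{B_\rho\times B_\rho}K(\cosh(\beta\delta)-1)\,gg'\le C\log^2R .
$$
For the original function $h$, this reads
$$
r_0^{-2\beta}\iint_{B_{r_0}\times B_{r_0}}K(\cosh(\beta\delta)-1)\,(Dh)^+\big((Dh)^+\big)'\le CR^{2(a-1-\mu-\beta)}\log^2R .
$$
The right side tends to zero as $R\to\infty$. The kernel is positive a.e.\ and $r_0$ is arbitrary, so $Dh\le0$ a.e.
\end{proof}

\section{Proof of Theorem \ref{thmdomain}}

Blow-up near the boundary will be excluded by the next lemma. It is a variant, for stable solutions, of Dancer's monotonicity theorem \cite{Dancer}. We write $\Pi=\{x_n>0\}$.

\begin{lemma}\label{halfspace}
Let $h,V\ge0$ be bounded in $\Pi$, with $h$ continuous and $h\not\equiv0$. Assume that $v=G_\Pi h$ is bounded and that \eqref{dual} and \eqref{convex} hold in $\Pi$. Then $v$ does not attain its supremum.
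\end{lemma}

\begin{proof}
Fix $d>0$. Let $\Sigma=\{0<x_n<d\}$, let $\bar x$ be the reflection of $x$ across $\{x_n=d\}$, and write $\bar\phi(x)=\phi(\bar x)$. It suffices to show that $w=v-\bar v<0$ in $\Sigma$.

The function $e^{t\Delta_\Pi}h(x)-e^{t\Delta_\Pi}h(\bar x)$ is bounded and caloric in $\Sigma$. It vanishes for $x_n=d$ and is negative for $x_n=0$. So it is strictly smaller than $e^{t\Delta_\Sigma}(h-\bar h)$. By \eqref{green} and \eqref{convex},
\begin{equation}\label{reflect}
w<G_\Sigma(h-\bar h)\le G_\Sigma(Vw^+)\qquad\text{in }\Sigma .
\end{equation}

We claim that $T=V^{1/2}G_\Sigma V^{1/2}$ has norm less than one on $L^2(\Sigma)$. Split the integral \eqref{green} at $t=\ep$ to write $T=T_{<}+T_{>}$, and fix $\ep$ so small that $\|T_<\|\le1/2$. There is $c>0$ such that
$$
p_\Pi\ge(1+c)\,p_\Sigma\qquad\text{in }[\ep,\infty)\times\Sigma\times\Sigma .
$$
Indeed, $p_\Sigma/p_\Pi$ is the quotient of the heat kernels of $(0,d)$ and $(0,\infty)$. It equals the quotient of the radial heat kernels of $B_d\subset\R^3$ and of $\R^3$. At $t=\ep$ the latter is continuous and less than one on $[0,d]^2$. The semigroup property extends the bound to $t>\ep$.

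Now \eqref{dual} says that $\|V^{1/2}G_\Pi V^{1/2}\|\le1$. All kernels are nonnegative, so $\|T+cT_>\|\le1$. Hence $(1+c)\|T\|\le1+c/2$, which proves the claim.

In the strip, $G_\Sigma\le CGe^{-c'|x-x'|}$ for some $c'>0$. By Schur's test, $e^{-\sigma|x|}Te^{\sigma|x|}$ still has norm less than one for small $\sigma>0$. The bounded function $\phi=V^{1/2}w^+$ satisfies $0\le\phi\le T\phi$ by \eqref{reflect}, and $e^{-\sigma|x|}\phi\in L^2$. Thus $\phi=0$, and \eqref{reflect} gives $w<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdomain}]
Suppose that $u^*$ is unbounded.

\step1 We show that $\|u_\lambda\|_\infty$ takes every large value. Let $\lambda_0<\lambda_1<\lambda^*$, $t\in(0,1)$ and $\lambda_t=(1-t)\lambda_0+t\lambda_1$. Since $f(u_{\lambda_0})\le f(u_{\lambda_1})$ and $f$ is convex,
\begin{align*}
(1-t)\lambda_0f(u_{\lambda_0})+t\lambda_1f(u_{\lambda_1})&\ge\lambda_t\big((1-t)f(u_{\lambda_0})+tf(u_{\lambda_1})\big)\\
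&\ge\lambda_tf\big((1-t)u_{\lambda_0}+tu_{\lambda_1}\big).
\end{align*}
By minimality, $u_{\lambda_t}\le(1-t)u_{\lambda_0}+tu_{\lambda_1}$. So $\|u_\lambda\|_\infty$ is convex in $\lambda$, hence continuous on $(0,\lambda^*)$. By assumption it tends to infinity.

\step2 We choose heights $M_j\to\infty$ and amplitudes $L_j>0$.

In case (a), fix $N\ge2$ with $-2s/(N+1)>\gamma$. Let $M_j$ maximize $(j-t)^Nf(t)$ on $[0,j]$, and let $L_j=j-M_j$. Then $f(M_j)\ge2^{-N}f(j/2)$, so $M_j\to\infty$. For large $j$,
\begin{equation}\label{peaka}
L_jf'(M_j)=Nf(M_j),\qquad f(M_j-L_jt)\le(1+t)^{-N}f(M_j)\quad(0\le t\le M_j/L_j).
\end{equation}
By convexity $M_jf'(M_j)\ge f(M_j)-f(0)$, and so $L_j\le2NM_j$ for large $j$.

In case (b), note that $p>1$ by \eqref{hypf}, and put $N=p$. Let $M_j$ be the smallest $t>0$ with $f(t)=t^p/j$, and let $L_j=M_j$. Then $M_j\to\infty$ and
\begin{equation}\label{peakb}
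L_jf'(M_j)\le Nf(M_j),\qquad f(tM_j)\ge t^pf(M_j)\quad(0\le t\le1).
\end{equation}

By Step 1, there are $\lambda_j\to\lambda^*$ and $x_j\in\Omega$ such that $u_j=u_{\lambda_j}$ has maximum $M_j$ at $x_j$. Define $\ep_j$ by $\ep_j^{2s}\lambda_jf(M_j)=L_j$. Then $\ep_j\to0$ by \eqref{hypf}. On $\Omega_j=(\Omega-x_j)/\ep_j$ set
$$
v_j(x)=\frac{u_j(x_j+\ep_jx)}{L_j},\qquad h_j=\frac{f(L_jv_j)}{f(M_j)},\qquad V_j=\frac{L_jf'(L_jv_j)}{f(M_j)} .
$$
We have $v_j=G_{\Omega_j}h_j$, and
$$
0\le h_j\le1=h_j(0),\qquad0\le V_j\le N,\qquad b_j:=v_j(0)=\max v_j\ge\frac1{2N}.
$$
Moreover, \eqref{dual} and \eqref{convex} hold in $\Omega_j$. In particular, increments of $h_j$ are at most $N$ times those of $v_j$.

Split \eqref{green} at $t=1$ to write $v_j=S_j+U_j$, where $S_j$ comes from $t<1$. By \eqref{heat}, the functions $S_j\ge0$, extended by zero, are uniformly bounded and uniformly equicontinuous. Also,
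\begin{equation}\label{Uj}
|\nabla^2U_j|\le C,\qquad U_j\le b_j\le U_j(0)+C,\qquad U_j=0\ \text{ on }\partial\Omega_j .
\end{equation}
Let $d_j=\operatorname{dist}(0,\partial\Omega_j)$. We pass to subsequences without further mention.

In Steps 3 and 4, $\Omega_j$ converges to a half-space or to $\R^n$. The heat kernels then converge, by comparison with interior and exterior balls. They are dominated by $p_{\R^n}$, so the Green functions converge pointwise and in $L^1_{\rm loc}$. Therefore \eqref{dual} passes to a weak-$*$ limit $V$ of $V_j$. So does \eqref{convex}, once $v_j-b_j$ and $h_j$ converge locally uniformly.

\step3 Suppose that $d_j$ is bounded. Consider the normal line from the nearest boundary point through $0$, continued one unit beyond $0$. By \eqref{Uj}, the derivative of $U_j$ along this segment is at most $C$ somewhere beyond $0$. Hence it is at most $C$ on the whole segment, and $b_j\le C$.

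It follows that $U_j$ is uniformly bounded and Lipschitz, so the $v_j$ are uniformly equicontinuous up to the boundary. Since $b_j\ge1/(2N)$, we also have $d_j\ge c>0$. After rigid motions, $\Omega_j\to\Pi$, $v_j\to v$ and $h_j\to h$. The function $v$ is bounded and attains its maximum at a point of $\Pi$ where $h=1$.

We have the identity
$$
v_j-e^{\Delta_{\Omega_j}}v_j=\frac1{\Gamma(s)}\int_0^\infty\big(t^{s-1}-(t-1)^{s-1}\one_{\{t>1\}}\big)e^{t\Delta_{\Omega_j}}h_j\,dt .
$$
The weight is integrable, so the identity passes to the limit. By Fatou's lemma $G_\Pi h\le v$, and $G_\Pi h$ satisfies the same limiting identity. Thus $v-G_\Pi h$ is a bounded fixed point of $e^{\Delta_\Pi}$. It vanishes, because $e^{t\Delta_\Pi}1\to0$ pointwise as $t\to\infty$. This contradicts Lemma \ref{halfspace}.

\step4 Suppose that $d_j\to\infty$. By \eqref{Uj}, $|\nabla U_j(0)|\le C$. Hence $v_j-b_j\to v$ and $h_j\to h$ locally uniformly in $\R^n$, with $v\le0=v(0)$ and $h(0)=1$. We shall verify \eqref{morrey} and \eqref{defv}. This contradicts Proposition \ref{liouville} and ends the proof.

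In case (a), convexity and \eqref{peaka} give, for every $t>0$,
$$
h_j\le tV_j+(1+t)^{-N}+f(0)/f(M_j).
$$
So $h\le tV+t^{-N}$. Taking $\phi=\one_{B_r(x_0)}$ in \eqref{dual}, we get $\int_{B_r(x_0)}V\le Cr^{2a}$. The choice $t=r^{2s/(N+1)}$ then gives \eqref{morrey} with $\mu=-2s/(N+1)>\max\{\gamma,-s\}$.

In case (b), $b_j=1$. By \eqref{peakb} and Fatou's lemma, $h\ge(1+v)^p$ and $1+v\ge Gh$. Hence the positive number $m=\inf_{B_r(x_0)}(1+v)$ satisfies
$$
m\ge cr^{-2a}\int_{B_r(x_0)}h\ge c'r^{2s}m^p .
$$
This gives $m\le Cr^{-\mu}$ and then \eqref{morrey}, with $\mu=2s/(p-1)>\gamma$.

Finally, let $\tilde v$ be the right side of \eqref{defv}. By \eqref{morrey},
$$
|\tilde v(x)|\le C+C\int_1^\infty t^{-1-\mu/2}\min\{1,|x|t^{-1/2}\}\,dt=o(|x|)\qquad\text{as }|x|\to\infty .
$$
By \eqref{heat} and dominated convergence, in the sense of distributions,
$$
\nabla^2v=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\nabla^2e^{t\Delta}h\,dt=\nabla^2\tilde v .
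$$
So $v-\tilde v$ is a linear function. Since $v\le0$ and $\tilde v=o(|x|)$, it is zero.
\end{proof}

\section{Proof of Theorem \ref{thmsharp}}

We first construct a singular stable solution. We then identify it with the extremal solution, by the arguments of \cite{BCMR,BV}.

\step1 Construction. In $B_1$ write $\nabla G_{B_1}1=-k_0(r)x$, with $k_0$ smooth on $[0,1)$. By \eqref{green},
$$
nk_0(0)=-\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\,\partial_t\big(e^{t\Delta_{B_1}}1\big)(0)\,dt>0 .
$$
Fix $r_0\in(0,1)$ such that $k_0>0$ and $2k_0+r\partial_rk_0>0$ on $[0,r_0]$. Let $\vartheta$ be smooth and nonincreasing, equal to $1$ near $0$ and supported in $[0,r_0)$. Put
$$
h_0(r)=\int_r^\infty\vartheta(t)\,t^{-\gamma-1-2s}\,dt .
$$
Since $\gamma<a-1$, we have $h_0\in W^{1,1}(\R^n)$.

Formula \eqref{symbol} with $m=0$, $k=1$ and $z=-\gamma-1$, together with \eqref{defgamma}, gives $G(r^{-\gamma-2-2s}x)=H^{-1}r^{-\gamma-2}x$. The Riesz potential of $(1-\vartheta)r^{-\gamma-2-2s}x$ is smooth. Using also \eqref{regpart}, we obtain
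$$
\nabla G_{B_1}h_0=-\big(H^{-1}r^{-\gamma-2}+k_1(r)\big)x,
$$
with $k_1$ smooth on $[0,1)$. Choose $b>0$ so large that $k=k_1+bk_0$ satisfies $k>0$ and $2k+r\partial_rk>0$ on $[0,r_0]$.

Let $h=h_0+b$ and $u=G_{B_1}h$. The heat semigroup of the ball preserves the class of nonnegative radially nonincreasing functions, so $u$ is radially nonincreasing. On $(0,r_0]$,
\begin{equation}\label{example}
-\partial_ru=\frac{1+Hr^{\gamma+2}k}{H\,r^{\gamma+1}}>0,\qquad
V:=\frac{\partial_rh}{\partial_ru}=\frac{H\vartheta}{r^{2s}(1+Hr^{\gamma+2}k)}<\frac H{r^{2s}} ,
\end{equation}
and $V$ is nonincreasing. We set $V=0$ for $r>r_0$.

Define $f(u(r))=h(r)$ for $r\le r_0$, and $f(t)=b$ for $t\le u(r_0)$. Then $f$ is smooth and positive, and $f'(u)=V$. Thus $f$ is nondecreasing and convex. By \eqref{example}, $u$ and $f$ have the asymptotic behavior stated in the theorem. In particular \eqref{hypf} holds and $\int^\infty dt/f<\infty$. Also $f'/f$ is bounded, since $V/h$ is. Because $\gamma<a$, we have $\int hu<\infty$, so $u\in\HH$.

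\step2 We show that $\lambda^*\ge1$ and that $u_\lambda\le u$ for $\lambda<1$. For $0<\lambda<1$, define $\Phi$ by
$$
\int_0^{\Phi(t)}\frac{d\sigma}{f(\sigma)}=\lambda\int_0^t\frac{d\sigma}{f(\sigma)} .
$$
On $[0,\infty)$, $\Phi$ is bounded, increasing and concave, $\Phi(t)\le t$, and $\Phi'=\lambda f(\Phi)/f$ is bounded and Lipschitz. By concavity,
$$
\Phi(u)-e^{t\Delta_{B_1}}\Phi(u)\ge\Phi'(u)\,(u-e^{t\Delta_{B_1}}u).
$$
Hence \eqref{energy} gives, for $0\le\xi\in C_c^\infty(B_1)$,
$$
\langle\Phi(u),\xi\rangle_\HH\ge\langle u,\Phi'(u)\xi\rangle_\HH=\lambda\int f(\Phi(u))\,\xi .
$$
So $\Phi(u)\le u$ is a bounded supersolution, and the claim follows by monotone iteration.

\step3 Conclusion. Let $v=\lim_{\lambda\nearrow1}u_\lambda\le u$. Then $v=G_{B_1}f(v)$ and $\int f(v)v<\infty$, so $v\in\HH$. For $w=u-v\ge0$, convexity gives
$$
\|w\|_\HH^2=\int(f(u)-f(v))\,w\le\int Vw^2 .
$$
By \eqref{energy} and $p_{B_1}\le p_{\R^n}$, the left side is at least the energy in $\R^n$ of the zero extension of $w$. By Hardy's inequality \cite{Herbst}, that energy is at least $H\int r^{-2s}w^2$. Since $V<Hr^{-2s}$, we conclude that $w=0$. Thus $v=u$ is unbounded, which forces $\lambda^*=1$ and $u^*=u$.\qed

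\end{document}
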